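# Geodesics with switchings and multiplicative preprojective algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the multiplicative preprojective algebra of every connected non-Dynkin quiver is prime and 2-Calabi–Yau, that it is free over its ring of parameters, and that its center is trivial unless the quiver is extended Dynkin. This proves a conjecture of Kaplan and Schedler, who treated quivers containing a cycle. We also prove their free product conjecture, and show that in extended Dynkin type the undeformed algebra is a noncommutative crepant resolution of its center. The proofs use a basis of broken geodesics on an orbifold surface, obtained by shortening paths with switchings, in the spirit of Honda, Krutowski, Tian and Yuan.

## 1. Introduction

Multiplicative preprojective algebras tie the representation theory of quivers to the topology of surfaces. Let $Q$ be a finite connected quiver, with loops and multiple edges allowed. Its double $\overline Q$ has a reverse arrow $a^*$ for each $a\in Q$. We set $a^{**}=a$, $\epsilon(a)=1$ and $\epsilon(a^*)=-1$. Paths are composed from left to right, and $s(a)$ is the source of $a$.

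Fix a commutative ring $R$ and a unit $q_v\in R$ for each vertex $v$. Let $L$ be the algebra obtained from $R\overline Q$ by inverting each $g_a=e_{s(a)}+aa^*$ at its vertex. After ordering the arrows of $\overline Q$, put
$$\rho_v=\prod_{s(a)=v}g_a^{\epsilon(a)},\qquad t_v=\rho_v-q_ve_v,\qquad \Lambda=\Lambda^q(Q)=L/J,$$
where $J$ is the ideal generated by the $t_v$. Crawley-Boevey and Shaw [CBS] introduced $\Lambda$ to study the Deligne–Simpson problem. It also governs microlocal sheaves on nodal curves [BK] and Fukaya categories of plumbings [EL].

**Conjecture** (Kaplan–Schedler [KS, §1]). *Let $Q$ be non-Dynkin and let $R=\Bbbk$ be a field. Then $\Lambda^q(Q)$ is 2-Calabi–Yau and prime, and the family is flat in $q$. If $Q$ is not extended Dynkin, the center is $\Bbbk$.*

Kaplan and Schedler proved this when $Q$ contains an unoriented cycle. A dg version of $\Lambda$ is 2-Calabi–Yau for every quiver [BCS]. When $Q$ is a star, the corner of $\Lambda$ at the central vertex is the Hecke algebra of an orbifold sphere, whose flatness is due to Etingof–Rains [ER] and Etingof–Oblomkov–Rains [EOR]. That corner is Morita equivalent to $\Lambda$ for generic $q$, but the equivalence fails at special values such as $q=1$. To our knowledge the conjecture was open for every tree, including $\widetilde D_n$ and $\widetilde E_n$.

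Our method comes from the work of Honda, Krutowski, Tian and Yuan [HKTY]; see also [HKTY2]. They shorten multipaths by a gradient flow and let a trajectory branch whenever two strands meet. The Hecke relation is then produced by counting these *switchings*. We do the same for one path and a finite set of points on a surface. When a shrinking path crosses the point attached to $v$, we use
$$(\text{path on one side})=q_v\cdot(\text{path on the other side})+(\text{first half})\cdot t_v\cdot(\text{second half}),$$
and go on shortening both terms. We keep the second term, so the process takes place in $L$. Linear independence can be checked there, and the ideal $J$ appears as the span of the terms with at least one switching.

From now on $Q$ is non-Dynkin. The results fall into three groups.

**(1)** Section 2 constructs a basis of $L$.

**Definition 1.1.** A *switching at $v$* is an element $t_v\rho_v^j$ with $j\in\mathbb Z$. A family $\mathcal B\subset\bigcup_{u,u'}e_uLe_{u'}$ containing the vertex idempotents is a *switching basis* if the composable words
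$$b_0\,\tau_1\,b_1\cdots\tau_n\,b_n,\qquad n\ge0, \tag{1.1}$$
form an $R$-basis of $L$. Here the $\tau_i$ are switchings, $b_i\in\mathcal B$, and none of $b_1,\dots,b_{n-1}$ is a vertex idempotent.

**Theorem 1.2.** *The algebra $L$ has a switching basis, for all $R$ and $q$.*

This is the *strong free product property* conjectured in [KS]. It is an ungraded form of Anick's inertness [An], and is analogous to the Cohen–Lyndon theorem for groups [CL].

**(2)** Section 3 draws the homological consequences. Let $\Lambda^{\mathrm{dg}}$ be obtained from $L$ by freely adjoining a loop $\zeta_v$ of degree $-1$ at each vertex, with $d\zeta_v=t_v$.

**Theorem 1.3.** *The algebra $\Lambda$ is a free $R$-module, and $\Lambda^{\mathrm{dg}}\to\Lambda$ is a quasi-isomorphism. If $R$ is a field, then $\Lambda$ is 2-Calabi–Yau.*

Flatness in $q$ is the case $R=\mathbb Z[q_v^{\pm1}]$.

**Corollary 1.4.** *Consider the plumbing of copies of $T^*S^2$ along a non-Dynkin tree. Over any field, the wrapped Floer $A_\infty$-algebra of its cotangent fibers has cohomology only in degree zero. In particular it is formal.*

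*Proof.* By [EL] this $A_\infty$-algebra is quasi-isomorphic to $\Lambda^{\mathrm{dg}}$. ∎

**(3)** Section 4 studies the ring structure over a field $\Bbbk$.

**Theorem 1.5.** *The algebra $\Lambda$ is prime. If $Q$ is not extended Dynkin, its center is $\Bbbk$.*

Theorems 1.3 and 1.5 prove the conjecture. The next statement was also predicted in [KS], and was proved there in type $\widetilde A$.

**Theorem 1.6.** *Let $Q$ be extended Dynkin, let $q=1$, and let $e$ be the idempotent of an extending vertex. Then $z\mapsto ze$ is an isomorphism $Z(\Lambda)\to e\Lambda e$, and $\Lambda$ is a noncommutative crepant resolution of $Z(\Lambda)$.*

Kaplan and Schedler further expect $\operatorname{Spec}Z(\Lambda)$ to be a multiplicative quiver variety. We do not address that identification.

**Question 1.7.** Can the switchings used here be combined with the switchings between strands in [HKTY], so as to give flat deformations of $\Lambda^{\otimes\kappa}\rtimes S_\kappa$ for all non-Dynkin quivers?

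## 2. The switching basis

### 2.1. The ideal of relations

Definition 1.1 makes sense for any algebra $A$ with vertex idempotents in which units $\rho_v\in e_vAe_v$ are given at some of the vertices.

**Lemma 2.1.** *Suppose $A$ has a switching basis $\mathcal B$, and let $I$ be the ideal generated by the $t_v$. Then the words (1.1) with $n\ge1$ form a basis of $I$. Moreover $\mathcal B$ gives a basis of $A/I$, and the elements $b\,t_v\,b'$ give a basis of $I/I^2$.*

*Proof.* Let $I_1\subset I$ be the span of the words with $n\ge1$. Let $I_2\subset I^2$ be the sum of the modules $b\,t_v^2R[\rho_v^{\pm1}]\,b'$ and the span of the words with $n\ge2$.

Take words $w,w'$. In $wt_vw'$, multiply together any switchings that have become adjacent. The result lies in $I_1$, and it lies in $I_2$ if $w\in I_1$. Hence $I=I_1$ and $I^2=I_2$. The last assertion follows from $t_vR[\rho_v^{\pm1}]=Rt_v\oplus t_v^2R[\rho_v^{\pm1}]$. ∎

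### 2.2. The orbifold of a quiver

A *leg of order $m\ge2$* is a chain of vertices $v_0,v_1,\dots,v_{m-1}$ in which $v_0$ has valence at least $3$, $v_{m-1}$ has valence $1$, and the others have valence $2$. We call $v_1,\dots,v_{m-1}$ *leg vertices*. All other vertices, and the arrows between them, form the *core*.

For a core vertex $v$, let $\Sigma_v$ be an oriented sphere with:

- one boundary circle for each of the $b_v$ core arrows of $\overline Q$ starting at $v$;
- one cone point of order $m$ for each leg of order $m$ attached at $v$;
- one further marked point $x_v$, which is given order $1$.

Its orbifold Euler characteristic is $\chi_v=2-b_v-\sum(1-1/m)$.

**Lemma 2.2.** *We have $\chi_v\le0$ for all $v$. Equality holds for all $v$ exactly when $Q$ is extended Dynkin.*

*Proof.* The inequality is clear if $b_v\ge2$. If $b_v=1$, then $v$ carries at least two legs. If $b_v=0$, then $Q$ is a star, and the stars with $\chi_v>0$ are Dynkin. The pieces with $\chi_v=0$ are the cylinder, the disk with two points of order $2$, and the spheres of types $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$. They assemble into exactly the extended Dynkin graphs. ∎

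Give $\Sigma_v$ a flat or hyperbolic metric, with angle $2\pi/m$ at each point of order $m$ and with geodesic boundary circles of length $1$ [Th, Ch. 13].

Take a tangent direction at $x_v$ as base point. Join it by disjoint arcs to the boundary circles and cone points, in the order of the corresponding arrows $a$. Name the resulting standard loops $g_a^{\epsilon(a)}$. They freely generate the fundamental group of the punctured piece, and their product $\rho_v$ is a small loop around $x_v$.

Now glue the circle of each core arrow $a$ to that of $a^*$ by the isometry which matches the ends of the arcs and takes $g_a$ to $g_{a^*}$. Since $\epsilon(a^*)=-\epsilon(a)$, the result is a closed oriented orbifold $\Sigma$ of nonpositive curvature. We call the glued circles *seams*, and we call the cone points and the $x_v$ *special points*. A point which is neither special nor on a seam is *ordinary*. An *end* is a special or ordinary point.

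For an end $x\in\Sigma_v$, put $e_x=e_v$ and fix a reference arc in $\Sigma_v$ from the base point to $x$. For cone points we use the arcs already chosen. The small loop around $x$ is then
$$c_x=\begin{cases}\rho_v&\text{if }x=x_v,\\ g_a&\text{if }x\text{ is the cone point of the leg with first arrow }a,\\ e_v&\text{if }x\text{ is ordinary.}\end{cases}$$

### 2.3. Taut paths and segments

Let $\Sigma^\circ$ be the complement of the special points, and let $\widehat\Sigma$ be the metric completion of its universal cover. Each added point has a neighborhood which is a cone with link $\mathbb R$. Thus $\widehat\Sigma$ is complete, simply connected and locally CAT(0). It is therefore CAT(0) [BH, II.3.14, II.4.1, II.11.1]. Branched covers of this kind are familiar from [Al].

By a *path* we mean the projection of a piecewise geodesic in $\widehat\Sigma$ which joins two ends and is transverse to the seams. At each special point that it passes, a path has a *signed angle* $\theta\in\mathbb R$, measured in the link from the backward direction to the forward one. At a special end it also records a winding relative to the reference arc. Winding has no length.

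A path is *taut* if it lifts to a geodesic. Equivalently, it is geodesic away from the special points and has $|\theta|\ge\pi$ at each of them. Every homotopy class contains exactly one taut path. The *weight* of a path is
$$|\beta|=\operatorname{length}(\beta)+\#\{\text{crossings of }\beta\text{ with seams}\}.$$

Cutting $\beta$ at the seams gives a word in the $g_a^{\pm1}$ and the core arrows, with one arrow for each crossing. The word is well defined up to free reduction and the relation $ag_{a^*}=g_aa$, which holds in $L$. So it defines an element $\langle\beta\rangle\in L$, and concatenation corresponds to multiplication.

A *pinch* is a subpath which crosses a lift of a seam and then crosses the same lift back, with no other crossing in between. It contributes a subword $ag_{a^*}^na^*$. Taut paths have no pinches, because lifts of seams are convex. By Lemma A.1, homotopic paths without pinches have the same number of crossings and define the same element of $L$.

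**Lemma 2.3** (Shortening). *The element $\langle\beta\rangle$ is a $\mathbb Z$-linear combination of elements $\langle\gamma\rangle$, where $\gamma$ is taut, has the same ends as $\beta$, and $|\gamma|\le|\beta|$. The inequality is strict if $\beta$ is not taut. If $\beta$ has a pinch, then $|\gamma|\le|\beta|-\frac12$.*

*Proof.* If there is no pinch, replace $\beta$ by the taut path in its class. Otherwise use
$$ag_{a^*}^na^*=g_a^{n+1}-g_a^n.$$
The second term is represented by replacing the pinch with the homotopic arc of the seam, which is no longer, and pushing this arc slightly off the seam. The first term is represented in the same way, with one more turn along the seam. Both paths have two fewer crossings than $\beta$, and their length exceeds that of $\beta$ by less than $\frac32$. Conclude by induction on the number of crossings. ∎

**Definition 2.4.** A *segment* is a nonconstant taut path all of whose signed angles equal $+\pi$. We identify segments which differ only by winding at their ends, and we fix one representative of each.

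Let $\widetilde\Sigma$ be the orbifold universal cover of $\Sigma$, and let $\Gamma$ be its deck group. It is a CAT(0) plane on which $\Gamma$ acts properly and cocompactly. Segments correspond to $\Gamma$-orbits of geodesic arcs in $\widetilde\Sigma$: the arc passes every special point on one fixed side. In particular, only finitely many segments of bounded weight join two given ends.

### 2.4. The local algebras

To each end $x$ we attach a subalgebra $L_x\subset L$ and an ideal $J_x\subset L_x$.

- If $x$ is the cone point of a leg $v_0,\dots,v_{m-1}$, then $L_x$ is generated by the arrows $a$ of the doubled leg and their elements $g_a^{\pm1}$. The ideal $J_x$ is generated by $t_{v_1},\dots,t_{v_{m-1}}$.
- If $x=x_v$, then $L_x=R[\rho_v^{\pm1}]$ and $J_x=(t_v)$.
- If $x$ is ordinary, then $L_x=Re_x$ and $J_x=0$.

Each relation $t_u$ is thereby assigned to exactly one special point, which we denote by $x(u)$. Put $D_x=e_xL_xe_x$ and $K_x=e_xJ_xe_x$.

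**Lemma 2.5.** *Let $x$ be a special point of order $m$. Then $L_x$ has a finite switching basis $\mathcal B_x$ for the relations assigned to $x$. Any $m$ consecutive powers of $c_x$ form a basis of $D_x/K_x$.*

For $x=x_v$ this is clear, with $\mathcal B_x=\{e_v\}$. The case of a leg is treated in Appendix B.

Suppose a segment $\sigma$ ends at $x$ and a segment $\sigma'$ starts there. The path $\sigma c_x^n\sigma'$ has signed angle $\theta_0\pm2\pi n/m$ at $x$. The integers $n$ for which this angle lies in $(-\pi,\pi]$ form the *window* of $(\sigma,\sigma')$. They are $m$ consecutive integers. If $U(\sigma,\sigma')$ is the span of the corresponding powers of $c_x$, Lemma 2.5 gives
$$D_x=U(\sigma,\sigma')\oplus K_x. \tag{2.1}$$
This is the switching rule. At a corner, the component in $U$ can be straightened, and the component in $K_x$ is kept.

### 2.5. Shortening with switchings

Fix ends $x,x'$, a vertex $u$ of $L_x$, and a vertex $u'$ of $L_{x'}$. A *chain* is a sequence $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_k)$ of segments, with $\sigma_i$ running from $x_{i-1}$ to $x_i$. We require $x_0=x$ and $x_k=x'$, and the other $x_i$ must be special. The case $k=0$ is allowed when $x=x'$. We consider products
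$$d_0\langle\sigma_1\rangle d_1\cdots\langle\sigma_k\rangle d_k\in e_uLe_{u'},\qquad d_i\in L_{x_i}. \tag{2.2}$$
Such a product is *normal* if each $d_i$ is a monomial, in the sense of Appendix A, and no $d_i$ with $0<i<k$ is a power of $c_{x_i}$ from the window.

**Lemma 2.6.** *The normal products form a basis of $e_uLe_{u'}$.*

*Proof.* By Appendix A, the monomials form a basis of $L$ and are indexed by a groupoid $\mathcal G$. We show that each monomial in $e_uLe_{u'}$ is exactly one normal product.

By van Kampen's theorem, the core arrows and the $g_a$ at core vertices generate the fundamental groupoid $\mathcal G^\circ$ of $\Sigma^\circ$. Let $\mathcal G_y$ be the groupoid indexing the monomials of $L_y$. Then $\mathcal G$ is obtained by amalgamating each $\mathcal G_y$ with $\mathcal G^\circ$ along the cyclic group generated by $c_y$. By the normal form theorem for amalgams, each element of $\mathcal G$ from $u$ to $u'$ has an expression
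$$f_0\pi_1f_1\cdots\pi_lf_l,\qquad f_i\in\mathcal G_{y_i},\quad \pi_i\in\mathcal G^\circ,\quad y_0=x,\quad y_l=x',$$
with two properties. For $0<i<l$, the point $y_i$ is a cone point and $f_i$ is not a power of $c_{y_i}$. If $y_{i-1}=y_i$, then $\pi_i$ is not a power of $c_{y_i}$. The expression is unique up to moving powers of $c_{y_i}$ between $f_i$ and its neighbors.

Represent $\pi_i$ by the taut path from $y_{i-1}$ to $y_i$, which is nonconstant. Cut it at every special point where its angle is not $+\pi$. At these points the angle lies outside $(-\pi,\pi]$. Hence each element of $\mathcal G$ has a unique normal expression (2.2).

It remains to check that the resulting word has no pinch, for then Lemma A.1 shows that it equals the corresponding monomial in $L$. An interior $f_i$ contains a leg arrow. So a pinch between core arrows would lie in a single $\pi_i$, which is taut. A pinch between leg arrows would either lie in a single monomial $f_i$, or force some $\pi_i$ with $y_{i-1}=y_i$ to be a power of $c_{y_i}$. All of these are impossible. ∎

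Put $M(\varnothing)=e_uL_xe_{u'}$, and for $k\ge1$ put
$$M(\boldsymbol\sigma)=e_uL_xe_x\otimes K_{x_1}\otimes\cdots\otimes K_{x_{k-1}}\otimes e_{x'}L_{x'}e_{u'}.$$

**Proposition 2.7.** *Formula (2.2) defines an isomorphism $\bigoplus_{\boldsymbol\sigma}M(\boldsymbol\sigma)\to e_uLe_{u'}$. Any product (2.2) of total weight at most $r$ lies in the sum of the $M(\boldsymbol\sigma)$ of total weight at most $r$.*

*Proof.* Define the *complexity* of a chain to be $(\sum|\sigma_i|,k)$, ordered lexicographically. Only finitely many chains have bounded complexity. Let $F_\kappa$ be the span of all products (2.2) of complexity at most $\kappa$, and define $F_{<\kappa}$ likewise.

*Step 1.* Consider a product of complexity $\kappa$ in which some interior $d_i=c_{x_i}^n$ comes from the window. We claim that it lies in $F_{<\kappa}$.

If the angle is $\pi$, then $\sigma_ic_{x_i}^n\sigma_{i+1}$ is a single segment. The weight is unchanged and $k$ drops. Otherwise this path is not taut, and Lemma 2.3 replaces it by taut paths of smaller weight. We cut these into segments and absorb the windings at their ends into $d_{i-1}$ and $d_{i+1}$. If one of the taut paths is constant, these two factors are multiplied together. In every case the complexity drops.

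*Step 2.* By Step 1 and induction, $F_\kappa$ is spanned by the normal products of complexity at most $\kappa$. These are independent by Lemma 2.6. So $F_\kappa/F_{<\kappa}$ is the direct sum, over the chains of complexity $\kappa$, of the modules obtained from $M(\boldsymbol\sigma)$ by replacing each $K_{x_i}$ with $D_{x_i}/U(\sigma_i,\sigma_{i+1})$. By (2.1), our map is an isomorphism on each graded piece. Both assertions follow. ∎

*Proof of Theorem 1.2.* Given vertices $u,u'$, put $x=x(u)$ and $x'=x(u')$. We let $\mathcal B$ contain the following elements of $e_uLe_{u'}$:

1. the elements of $\mathcal B_x$ from $u$ to $u'$, if $x=x'$;
2. the composable products $b\langle\sigma\rangle b'$, where $\sigma$ is a segment from $x$ to $x'$, $b\in\mathcal B_x$ and $b'\in\mathcal B_{x'}$.

Cut a word (1.1) at the segments occurring in it. Before the first segment and after the last one, we find arbitrary local words. Between two successive segments we find an arbitrary local word containing at least one switching. By Lemmas 2.1 and 2.5, these local words are bases of the tensor factors of $M(\boldsymbol\sigma)$. The theorem now follows from Proposition 2.7. ∎

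## 3. The Calabi–Yau property

*Proof of Theorem 1.3.* By Lemma 2.1, $\mathcal B$ is an $R$-basis of $\Lambda$.

*The dg algebra.* Let $E_v$ be the dg algebra obtained by freely adjoining $\zeta_v$ to $R[\rho_v^{\pm1}]$. Then
$$E_v=R\oplus\overline E_v,\qquad \overline E_v=t_vE_v\oplus\zeta_vE_v.$$
Left multiplication by $t_v$ is injective, so $\overline E_v$ is the cone of an isomorphism and is contractible. By Theorem 1.2, the complex $\Lambda^{\mathrm{dg}}$ is the direct sum of the complexes
$$b_0\,\overline E_{v_1}\,b_1\cdots\overline E_{v_n}\,b_n\cong\overline E_{v_1}\otimes\cdots\otimes\overline E_{v_n},$$
with the $b_i$ as in (1.1). Those with $n\ge1$ are contractible, and those with $n=0$ map isomorphically onto $\Lambda$.

*The bimodule resolution.* Let $S=\bigoplus_vRe_v$. Since $L$ is a localization of a path algebra, there is an exact sequence
$$0\to\bigoplus_{a\in\overline Q}Le_{s(a)}\otimes e_{s(a^*)}L\to L\otimes_SL\to L\to0.$$
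As $\Lambda$ is projective over $S$, tensoring the first two terms with $\Lambda$ on both sides computes $\operatorname{Tor}^L(\Lambda,\Lambda)$. We have $\operatorname{Tor}_0=\Lambda$ and $\operatorname{Tor}_1=J/J^2$, and Lemma 2.1 identifies $J/J^2$. This gives an exact sequence
$$0\to\bigoplus_v\Lambda e_v\otimes e_v\Lambda\to\bigoplus_{a\in\overline Q}\Lambda e_{s(a)}\otimes e_{s(a^*)}\Lambda\to\bigoplus_v\Lambda e_v\otimes e_v\Lambda\to\Lambda\to0, \tag{3.1}$$
whose first map sends $e_v\otimes e_v$ to the noncommutative differential of $\rho_v$.

The three projective terms form the complex of [CBS]. Over a field, and for any quiver, this complex is isomorphic to its bimodule dual shifted by $2$ [KS, §3]. Since (3.1) is exact, $\operatorname{RHom}_{\Lambda^e}(\Lambda,\Lambda^e)\cong\Lambda[-2]$. ∎

**Corollary 3.1.** *Over a field, $\operatorname{Hom}_\Lambda(F,\Lambda)=\operatorname{Ext}^1_\Lambda(F,\Lambda)=0$ for every finite-dimensional left or right module $F$.*

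*Proof.* Calabi–Yau duality gives $\operatorname{RHom}_\Lambda(F,\Lambda)=\operatorname{RHom}_{\Lambda^e}(\Lambda,\operatorname{Hom}_\Bbbk(F,\Lambda))\cong F^*[-2]$. ∎

## 4. Primeness and the center

In this section $R=\Bbbk$ is a field.

**Lemma 4.1.** *Every nonzero ideal $I\subset\Lambda$ contains a nonzero element of $e_v\Lambda e_{v'}$ for some core vertices $v,v'$.*

*Proof.* Let $f$ be the sum of the core idempotents. The algebra $\Lambda/\Lambda f\Lambda$ is spanned by the finitely many elements of $\mathcal B$ of the first kind. If $If=0$, then $I$ is a right module over this algebra and contains a nonzero finite-dimensional right ideal. This contradicts Corollary 3.1. The same argument applied to the left ideal $If$ gives $fIf\ne0$. ∎

### 4.1. Top segments

For ordinary points $o,p$, write $\Lambda(o,p)=e_o\Lambda e_p$. When $o=p$, we now count the constant path as a segment of weight $0$.

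**Lemma 4.2.** *The segments from $o$ to $p$ form a basis of $\Lambda(o,p)$. A path $\beta$ is a linear combination of segments of weight at most $|\beta|$.*

*Proof.* In Proposition 2.7, let $N$ be the sum of the $M(\boldsymbol\sigma)$ with $k\ge2$. Clearly $N\subset J$. Conversely, $e_oJe_p$ is spanned by elements $wt_vw'$. Expand $w$ using the ends $(o,x(v))$, and expand $w'$ using the ends $(x(v),p)$. Every resulting term has a factor in $K_{x(v)}$ between two segments, so it lies in $N$. Thus $N=e_oJe_p$, which proves the first claim. The second follows from Lemma 2.3 and Proposition 2.7. ∎

For nonzero $z\in\Lambda(o,p)$, let $|z|$ be the largest weight of a segment occurring in $z$. The segments of this weight are the *top segments* of $z$. By Lemma 4.2, $|zz'|\le|z|+|z'|$. We write $z\doteq\sigma$ if $\sigma$ is the only top segment of $z$.

The metric on $\widetilde\Sigma$ is of class $C^{1,1}$, so its geodesics extend uniquely. If $p'$ is near $p$, a segment $\sigma$ from $o$ to $p$ deforms in $\widetilde\Sigma$ to a segment $\sigma(p')$ from $o$ to $p'$. We write $[p,p']$ for the element defined by the short segment from $p$ to $p'$.

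**Lemma 4.3** (Moving an endpoint). *Let $z\in\Lambda(o,p)$ with $|z|>0$, and let $p'$ be close enough to $p$. Then the top segments of $z[p,p']$ are the segments of largest weight among the $\sigma(p')$, where $\sigma$ runs over the top segments of $z$.*

*Proof.* Let $\sigma^-$ be obtained from $\sigma$ by changing all its angles from $\pi$ to $-\pi$. By Lemma 2.5, at a point $x$ of order $m$ the element $c_x$ satisfies in $\Lambda$ a monic polynomial of degree $m$ with nonzero constant term. So a turn by $-\pi$ equals a nonzero multiple of the turn by $\pi$, plus a combination of turns with $|\theta|<\pi$. Lemma 2.3 then gives $\langle\sigma^-\rangle\doteq\sigma$.

The arc $\sigma(p')$ stays on one side of the line through $\sigma$. Hence $\langle\sigma(p')\rangle$ equals $\langle\sigma\rangle[p,p']$ or $\langle\sigma^-\rangle[p,p']$. It follows that $z[p,p']$ is a combination of the $\sigma(p')$ with nonzero coefficients, plus terms of weight at most $|z|-\eta$. Here $\eta>0$ does not depend on $p'$. The lemma follows by continuity of the weights. ∎

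**Lemma 4.4** (Sectors). *Let $\gamma$ be a top segment of $z\in\Lambda(o,p)$, with $|z|>0$, and let $\varepsilon>0$. There is an open arc $V$ of directions at $o$, containing the initial direction of $\gamma$, with the following property. For every sufficiently long segment $\sigma$ starting in $V$ and ending at an ordinary point, there is a path $w$ such that*
$$z\langle w\rangle\doteq\sigma,\qquad |w|\le|\sigma|-|z|+\varepsilon.$$
*Outside initial pieces of bounded length, $w$ and $\sigma$ coincide.*

*Proof.* Prolong $\gamma$ slightly to a point $p_1$. The other top segments arrive at $p$ in other directions, so they gain less weight. By Lemma 4.3, $z[p,p_1]\doteq\gamma(p_1)$. Applying the lemma again gives
$$z[p,p_1][p_1,p']\doteq\gamma(p')$$
for all $p'$ in a small disk about $p_1$, whose radius we take below $\varepsilon/2$. The initial directions of these $\gamma(p')$ fill an open arc $V$. A long segment starting in $V$ is a straight concatenation $\gamma(p')\sigma'$. Let $w$ run from $p$ to $p_1$, then to $p'$, and then along $\sigma'$. ∎

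The same proof applies to left multiplication and terminal directions.

### 4.2. The wild case

Assume that $Q$ is not extended Dynkin. By Lemma 2.2, $\Gamma$ is a cocompact Fuchsian group. Its boundary is the visual boundary of $\widetilde\Sigma$, which is the circle of directions at any point. The pairs of fixed points of hyperbolic elements are dense in $\partial\Gamma\times\partial\Gamma$ [Gr, §8.2]. Applying high powers of such elements to a lift of $o'$ gives:

$(*)$ Given ordinary points $o,o'$ and nonempty open arcs $V,V'$ of directions at them, there are arbitrarily long segments from $o$ to $o'$ which start in $V$ and end in $V'$.

*Verification of primeness.* Let $I,I'$ be nonzero ideals. By Lemma 4.1 they contain nonzero elements $z\in\Lambda(o,p)$ and $z'\in\Lambda(p',o')$. We take $p\ne o$ and $p'\ne o'$, so both have positive weight. Lemma 4.4 gives an arc $V$ for $z$, and its mirror image gives an arc $V'$ for $z'$.

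Take a long segment $\sigma$ as in $(*)$, and cut it at an ordinary point near its middle into $\sigma_1$ and $\sigma_2$. There are paths $w,w'$ with $z\langle w\rangle\doteq\sigma_1$ and $\langle w'\rangle z'\doteq\sigma_2$. Then
$$z\langle w\rangle\langle w'\rangle z'\doteq\sigma, \tag{4.1}$$
so $II'\ne0$.

*Verification that the center is trivial.* Let $z$ be central, and put $z_o=ze_o\in\Lambda(o,o)$. Suppose $|z_o|>0$.

Choose an open arc $V'$ at $o$ whose closure avoids the initial directions of all segments in $z_o$. If a long segment ends in $V'$ and is followed by a nonconstant segment of $z_o$, the two form a corner at $o$. Cutting this corner inside a fixed small disk saves a length $\eta>0$, which can be chosen to depend only on $z_o$ and $V'$.

Take $\varepsilon<\min(\eta,|z_o|)$, and apply Lemma 4.4 and $(*)$. We obtain a segment $\sigma$ from $o$ to $o$ ending in $V'$, and a path $w$ with $|z_o\langle w\rangle|=|\sigma|$. On the other hand, cutting corners gives
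$$|\langle w\rangle z_o|\le|w|+|z_o|-\min(\eta,|z_o|)<|\sigma|.$$
This contradicts centrality. So $z_o=\lambda e_o$ for some $\lambda\in\Bbbk$. The central element $z-\lambda$ kills $e_o\ne0$, and $\Lambda$ is prime, so $z=\lambda$.

### 4.3. The extended Dynkin case

Primeness in type $\widetilde A$ is proved in [KS], so let $Q$ have type $\widetilde D$ or $\widetilde E$. Then $\widetilde\Sigma$ is the Euclidean plane, and $\Gamma$ is crystallographic with rotation group $\Gamma_0$. Each segment has a well-defined direction in $S^1/\Gamma_0$.

Seams occur only in type $\widetilde D_n$ with $n\ge5$. There $\Gamma_0=\{\pm1\}$, and the seams lift to parallel lines, which we call vertical.

Statement $(*)$ still holds if the images of $V$ and $V'$ in $S^1/\Gamma_0$ meet, because a lattice coset has arbitrarily distant points in every open sector. So (4.1) proves primeness once we can steer a top segment into $V'$.

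**Lemma 4.5** (Steering). *Let $z\in\Lambda(o,p)$ with $|z|>0$. Let $\Theta\subset S^1/\Gamma_0$ be the set of directions of top segments of the elements $z\langle w\rangle$, where $w$ runs over paths from $p$ to ordinary points. Then $\Theta$ is dense.*

*Proof.* By Lemma 4.4, $\Theta$ is nonempty and open. Let $y=z\langle w\rangle$ have a top segment $\gamma$ which makes an angle $\phi>0$ with the vertical. If there are no seams, put $\phi=\pi/2$.

Let $\delta$ be a unit speed ray from the endpoint of $\gamma$, at an angle less than $\phi/2$ from $\gamma$. Excluding countably many rays, we assume that $\delta$ misses the special points. We also assume that no geodesic from $o$ to a point where $\delta$ crosses a seam meets a special point. Put
$$y_t=y\langle\delta|_{[0,t]}\rangle,\qquad r(t)=|y_t|.$$
Let $\alpha(t)$ be the least angle between $\delta$ and a top segment of $y_t$. We show that $\alpha(t)$ decreases to $0$.

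*Step 1 (Between seams).* By Lemma 4.3, $r$ is locally the maximum of finitely many functions $t\mapsto|\sigma(\delta(t))|$. Each is a constant plus the Euclidean distance $\ell$ from a fixed point to $\delta(t)$. If the corresponding segment makes an angle $\psi$ with $\delta$, its first two derivatives are $\cos\psi$ and $\sin^2\psi/\ell$. Hence $r$ is convex, with right derivative $\cos\alpha$, and almost everywhere
$$(\cos\alpha)'\ge\sin^2\alpha/r. \tag{4.2}$$

*Step 2 (Across a seam).* Suppose $\delta$ crosses a seam at time $t_0$, and $\alpha<\phi/2$ before that time. Near $t_0$, the segments of bounded weight from $o$ to $\delta(t)$ form finitely many continuous families which miss the special points. So the coefficients of $y_t$ are constant just before $t_0$.

A family which reaches the seam from the same side as $\delta$ continues across it with the same coefficient, and its weight jumps by $1$. A family which comes from the other side acquires a pinch. By Lemma 2.3, its contribution just after $t_0$ has weight at most $r(t_0^-)+\frac12+o(1)$. The top segment realizing $\alpha$ is of the first kind, because $\alpha<\phi/2$. Therefore $r$ jumps by exactly $1$, and $\alpha$ does not increase at $t_0$.

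*Step 3.* It follows that $\alpha$ is nonincreasing for all time. Since $r(t)=O(1+t)$, the integral of $1/r$ diverges, and (4.2) forces $\alpha(t)\to0$. So the direction of $\delta$ lies in $\overline\Theta$.

We have shown that $\overline\Theta$ contains the arc of radius $\phi/2$ about the direction of $\gamma$. Hence $\overline\Theta$ is open and closed in the set of nonvertical directions of $S^1/\Gamma_0$. This set is connected, so $\Theta$ is dense. ∎

This completes the proof of Theorem 1.5.

### 4.4. Proof of Theorem 1.6

We use two known results. The multiplicative preprojective algebra of a Dynkin quiver is finite-dimensional [CBS], so $\Lambda/\Lambda e\Lambda$ is finite-dimensional. For $q=1$, the corner $Z=e\Lambda e$ is commutative and is the coordinate ring of a surface in affine $3$-space ([Sh, Theorem 4.1.1]; see also [KS, §6]).

*Step 1 (The center).* Consider the multiplication map $\Lambda e\otimes_Ze\Lambda\to\Lambda$ of right $\Lambda$-modules. Its cokernel is finite-dimensional. Its kernel is killed by $e$, so it is a sum of finite-dimensional modules. Applying $\operatorname{Hom}_\Lambda(-,\Lambda)$ and Corollary 3.1, we obtain
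$$\Lambda\cong\operatorname{Hom}_\Lambda(\Lambda e\otimes_Ze\Lambda,\Lambda)=\operatorname{End}_Z(\Lambda e).$$
Right multiplication by $y\in Z$ commutes with every endomorphism. It is therefore given by a central element $z$, and $ze=y$. Conversely, a central element with $ze=0$ acts as zero on $\Lambda e$, so it vanishes. Thus $Z(\Lambda)\cong Z$. This ring is a domain by Theorem 1.5.

*Step 2 (The resolution).* The right ideal $\Lambda e\Lambda$ has finite codimension in a finitely generated algebra, so it is finitely generated, and its generators can be taken in $\Lambda e$. Hence $\Lambda e$ and $\Lambda$ are finite $Z$-modules.

By Corollary 3.1, neither $\Lambda$ nor $\Lambda/y\Lambda$, for $0\ne y\in Z$, has a nonzero finite-dimensional submodule. So $\Lambda$ has depth $2$ at every maximal ideal of $Z$, and so do its summands $Z$ and $\Lambda e$.

By (3.1), $\Lambda$ has finite global dimension. At a prime $\mathfrak p$ of height one we have $\Lambda_{\mathfrak p}e\Lambda_{\mathfrak p}=\Lambda_{\mathfrak p}$. So $Z_{\mathfrak p}$ is Morita equivalent to $\Lambda_{\mathfrak p}$ and is regular. By Serre's criterion $Z$ is normal. It is Gorenstein because it is a hypersurface, and $\Lambda e$ is reflexive.

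Thus $\Lambda$ is the endomorphism ring of a reflexive $Z$-module, is maximal Cohen–Macaulay, and has finite global dimension. It is therefore a noncommutative crepant resolution of $Z$ [VdB]. ∎

## Appendix A. Monomials

The algebra $L$ is generated over $S$ by the arrows $a\in\overline Q$ and the loops $g_a^{\pm1}$, subject to the rewriting rules
$$g_a^{\pm1}g_a^{\mp1}\to e_{s(a)},\qquad a\,g_{a^*}^{\pm1}\to g_a^{\pm1}a,\qquad aa^*\to g_a-e_{s(a)}.$$
These decrease the length-lexicographic order in which arrows are larger than the loops $g_a^{\pm1}$. The overlaps are
$$g_a^{\pm1}g_a^{\mp1}g_a^{\pm1},\qquad a\,g_{a^*}^{\pm1}g_{a^*}^{\mp1},\qquad aa^*a,\qquad aa^*g_a^{\pm1}.$$
In either order of reduction they give $g_a^{\pm1}$, $a$, $g_aa-a$ and $g_a^{\pm1}(g_a-e_{s(a)})$, respectively. By the diamond lemma [Be], the irreducible words form a basis of $L$. We call them *monomials*. Such bases are also used in [KS].

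Replacing the third rule by $aa^*\to e_{s(a)}$ defines a groupoid $\mathcal G$. The same check shows that its elements have the same normal forms. So the monomials are indexed by $\mathcal G$.

A *pinch* in a word is a subword $aha^*$, where $h$ contains no arrows and freely reduces to a power of $g_{a^*}$.

**Lemma A.1.** *A word without pinches is equal in $L$ to the monomial indexed by its class in $\mathcal G$. The two have the same number of arrows.*

*Proof.* The first two rules preserve the number of arrows and create no pinches. So the word reaches its normal form without use of the third rule, and this reduction is valid in both $L$ and $\mathcal G$. ∎

## Appendix B. Legs

We prove Lemma 2.5 for a leg $v_0,\dots,v_{m-1}$. Over a field, the free product property of a leg is a case of the results on partial preprojective algebras in [KS]. We give a direct argument over $R$.

Write $e_i=e_{v_i}$. Let $a_i$ be the arrow of $\overline Q$ from $v_{i-1}$ to $v_i$, and put $g_i=g_{a_i}$, $h_i=g_{a_i^*}$ and $g_m=e_{m-1}$. Then $\rho_{v_i}$ is a product of $h_i^{\pm1}$ and $g_{i+1}^{\pm1}$. Let $L_i$ be the localized path algebra of the chain $v_i,\dots,v_{m-1}$, and let $\Lambda_i$ be its quotient by the relations at $v_{i+1},\dots,v_{m-1}$. We prove the following by descending induction on $i$:

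1. $L_i$ has a finite switching basis $\mathcal B_i$ for these relations;
2. any $m-i$ consecutive powers of $g_{i+1}$ form a basis of $e_i\Lambda_ie_i$.

Both are trivial for $L_{m-1}=Re_{m-1}$, and the case $i=0$ is the lemma.

*Verification of (1).* Let $A$ be obtained from $L_i$ by freely adjoining the invertible loop $h_i$. Equivalently, we may freely adjoin the invertible loop $\rho_{v_i}$. By the usual basis of a free product, $\mathcal B_i$ is a switching basis of $A$ for the relations at $v_i,\dots,v_{m-1}$.

Put $a=a_i$ and form the direct sum
$$Re_{i-1}\oplus A\oplus aA\oplus Aa^*\oplus aAa^*,$$
whose last three terms are formal copies of $e_iA$, $Ae_i$ and $e_iAe_i$. The rule $a^*a=h_i-e_i$ makes it an associative algebra. In this algebra $e_{i-1}+aa^*$ has inverse $e_{i-1}-ah_i^{-1}a^*$, so the algebra is $L_{i-1}$. Consequently
$$\mathcal B_{i-1}=\{e_{i-1}\}\cup\mathcal B_i\cup a\mathcal B_i\cup\mathcal B_ia^*\cup a\mathcal B_ia^*$$
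is a switching basis, where only composable products are taken.

*Verification of (2).* By Lemma 2.1,
$$e_{i-1}\Lambda_{i-1}e_{i-1}=Re_{i-1}\oplus a(e_i\Lambda_ie_i)a^*,$$
and the second summand is a copy of $e_i\Lambda_ie_i$. In $\Lambda_{i-1}$, the element $h_i$ is a unit of $R$ times $g_{i+1}^{\pm1}$. Also $ah_i^na^*=g_i^{n+1}-g_i^n$. So $e_{i-1}$ and the elements $g_i^{n+1}-g_i^n$ with $0\le n<m-i$ form a basis. Hence so do $e_{i-1},g_i,\dots,g_i^{m-i}$. Multiplying by a power of the unit $g_i$ completes the induction. ∎
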